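\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\dP}{\mathbb P}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{The phase diagram of correlation detection in trees\\ at finite degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

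\begin{abstract}
Local methods for aligning two sparse correlated random graphs rest on a test of correlation between two Galton--Watson trees with mean degree $\lambda$ and correlation $s$. The threshold $s_c(\lambda)$ of this test was known for $\lambda$ close to $1$, and in the limit $\lambda\to\infty$, where it tends to $\sqrt\alpha$, with $\alpha$ Otter's constant.

We characterize it for every $\lambda>1$. It is the unique solution of an equation in the moments of order $\theta\in[1,2]$ of the likelihood ratio, and detection fails at the threshold itself. We deduce that $s_c(\lambda)$ equals $\sqrt\alpha$ exactly once $\lambda$ exceeds an explicit absolute constant. We also deduce that the natural formula $s_c(\lambda)=\max(1/\lambda,\sqrt\alpha)$ is false: the threshold is strictly larger on an interval of degrees containing $\lambda=2$. Finally, for $s\ge0.82$, partial graph alignment can be done in polynomial time at every constant degree where it is information-theoretically possible.
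\end{abstract}

\section{Introduction}

In sparse graph alignment, one looks for the hidden vertex correspondence between two Erd\H os--R\'enyi graphs with mean degree $\lambda$ and edge correlation $s$, drawn from the correlated model $\mathsf G(n,\lambda/n,s)$. Ganassali's thesis \cite{Gan22} reduces the recovery of a positive fraction of this correspondence to a testing problem on trees, and ends by solving that problem in the limit of large $\lambda$. The present paper treats fixed $\lambda$.

\subsubsection*{Correlation detection in trees}

Let $\lambda>0$ and $s\in(0,1)$. Under the null distribution $\dQ$, the rooted trees $T,T'$ are independent Galton--Watson trees with offspring $\Poi(\lambda)$. Under the correlated distribution $\dP$, they grow from a common root. A common vertex has $\Poi(\lambda s)$ common children, $\Poi(\lambda(1-s))$ children in $T$ only and $\Poi(\lambda(1-s))$ children in $T'$ only. Any other vertex has $\Poi(\lambda)$ children in its own tree. All these numbers are independent. The common vertices form the \emph{intersection tree} $\tau^\star$.

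We observe $T$ and $T'$ as two unlabeled trees cut at depth $d$. Write $\dP_d,\dQ_d$ for the two laws of this observation, and let
\[
L_d:=\frac{\dP_d}{\dQ_d},\qquad \KL_d:=\dE_\dP[\log L_d].
\]
A \emph{one-sided test} is a sequence of events $A_d$ with $\dQ_d(A_d)\to0$ and $\liminf_d\dP_d(A_d)>0$.

\subsubsection*{Related work}

Ganassali, Massouli\'e and Lelarge (\cite[Theorems 1 and 2]{GML24}, \cite[Chapter 6]{Gan22}) proved that
\begin{equation}\label{eq:GML}
\text{a one-sided test exists}\iff \lambda s>1\ \text{ and }\ \KL_d\to\infty .
\end{equation}
They also proved that in this case the polynomial-time algorithm \texttt{MPAlign} achieves \emph{one-sided partial alignment} in $\mathsf G(n,\lambda/n,s)$: with high probability it outputs $\Omega(n)$ correct pairs and $o(n)$ wrong ones. With unlimited computation, partial alignment is possible if and only if $\lambda s>1$ \cite{GML21,DD23}.

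Let $\alpha=0.33832\ldots$ be Otter's constant. Ganassali, Massouli\'e and Semerjian (\cite{GMS24}, \cite[Chapter 7]{Gan22}) showed that there is no one-sided test if $s\le\sqrt\alpha$, and that there is one if $s>\sqrt\alpha$ and $\lambda\ge\lambda(s)$. Their $\lambda(s)$ comes from a Gaussian limit and is not controlled as $s\downarrow\sqrt\alpha$. The conclusion is thus that the threshold tends to $\sqrt\alpha$ as $\lambda\to\infty$; see the survey \cite{Mas25}. The chandelier algorithm \cite{MWXY23} and the asymmetric extension \cite{MM25} likewise take $\lambda$ large given $s$, and \cite{CWY26a,CWY26b} treat diverging degrees.

To our knowledge, the threshold was known exactly only for $1<\lambda\le1.178$, where it equals $1/\lambda$ (see \cite[Section 1.2]{GMS24}). Numerical studies at finite degree appear in \cite{PSSZ22,MS24}.

\subsubsection*{Main results}

For $\theta\in[1,2]$, define
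\begin{equation}\label{eq:psi}
M_d(\theta):=\dE_\dQ[L_d^\theta],\qquad
\psi_d(\theta):=\lambda^{2-\theta}s^\theta M_d(\theta),\qquad
\Psi_d(\lambda,s):=\min_{\theta\in[1,2]}\psi_d(\theta).
\end{equation}
Since $(L_d)$ is a $\dQ$-martingale, $M_d(\theta)$ and $\psi_d(\theta)$ increase with $d$. Call their limits $M(\theta),\psi(\theta)\in(0,\infty]$. The function $\psi$ is lower semicontinuous, and we set
\[
\Psi(\lambda,s):=\min_{\theta\in[1,2]}\psi(\theta).
\]
The two known obstructions are the endpoints of this minimum: $\psi(1)\le1$ means $\lambda s\le1$, and $\psi(2)\le1$ means $s\le\sqrt\alpha$. Our first result says that the exponents in between give all the remaining obstructions.

\begin{theorem}[The threshold at every degree]\label{thm:main}
For $\lambda>0$ and $s\in(0,1)$, the following are equivalent:
\begin{itemize}
\item[$(i)$] a one-sided test exists;
\item[$(ii)$] $\Psi(\lambda,s)>1$;
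\item[$(iii)$] $\Psi_d(\lambda,s)>1$ for some finite $d$;
\item[$(iv)$] $\lambda s>1$, and $\KL_d>2\log(1/s)$ for some finite $d$.
\end{itemize}
For every $\lambda>1$, the equation $\Psi(\lambda,s)=1$ has a unique solution $s=s_c(\lambda)$ in $(0,1)$, and these conditions hold if and only if $s>s_c(\lambda)$.
\end{theorem}

Unlike \eqref{eq:GML}, conditions $(iii)$ and $(iv)$ can be certified at a single depth. Condition $(iv)$ also shows that the transition is discontinuous whenever $\lambda s_c(\lambda)>1$: the limit of $\KL_d$ is at most $2\log(1/s_c)$ at the threshold, and infinite above it.

\begin{theorem}[Three regimes]\label{thm:phases}
The function $s_c$ is continuous on $(1,\infty)$ and satisfies
\[
\max(1/\lambda,\sqrt\alpha)\le s_c(\lambda)\le\max(1/\lambda,0.82).
\]
There is $\lambda_{\rm t}$ with $1/0.82\le\lambda_{\rm t}<1/\sqrt\alpha$ such that:
\begin{itemize}
\item[$(a)$] $s_c(\lambda)=1/\lambda$ if and only if $\lambda\le\lambda_{\rm t}$;
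\item[$(b)$] $s_c(\lambda)>\max(1/\lambda,\sqrt\alpha)$ for $\lambda_{\rm t}<\lambda\le2.3$;
\item[$(c)$] $s_c(\lambda)=\sqrt\alpha$ for all $\lambda\ge10^6$.
\end{itemize}
\end{theorem}

The numerical constants are not optimized. Proposition \ref{prop:entropy} gives a necessary and sufficient condition for $s_c(\lambda)=\sqrt\alpha$.

\begin{corollary}[Consequences for graph alignment]\label{cor:graphs}
In $\mathsf G(n,\lambda/n,s)$, \texttt{MPAlign} achieves one-sided partial alignment in polynomial time whenever $\lambda>1$ and $s>s_c(\lambda)$. This covers all $s>\sqrt\alpha$ when $\lambda\ge10^6$, and the whole feasible range $\lambda s>1$ when $s\ge0.82$.
\end{corollary}

\begin{remark}
When $\KL_d$ stays bounded, the local algorithms defined in \cite[Section 2]{Mas25} cannot achieve one-sided partial alignment. Point $(b)$ therefore gives parameters at which they all fail, although partial alignment is information-theoretically possible \cite{DD23} and the correlation of the two graphs can be detected in polynomial time \cite{MWXY24}.
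\end{remark}

\subsubsection*{Proof scheme and paper organization}

Section \ref{sec:prelim} collects the tools. Section \ref{sec:positive} proves $(iii)\Rightarrow(i)$ by counting pairs of paths along which the dangling subtrees look correlated. Section \ref{sec:stability} shows that if $\Psi<1$, then detection remains impossible at nearby parameters. This forces $\Psi=1$ at the threshold.

Points $(b)$ and $(c)$ of Theorem \ref{thm:phases} then become statements about the single value $s=\sqrt\alpha$, where the likelihood ratio is still bounded in $L^2$. They are proved in Sections \ref{sec:intermediate} and \ref{sec:otter}. Two computations are deferred to Appendix \ref{app}.

\section{Notations and preliminaries}\label{sec:prelim}

Throughout, we write
\[
a:=\lambda s,\qquad w:=s/\lambda,\qquad\text{so that}\qquad \psi_d(\theta)=a\,w^{\theta-1}M_d(\theta).
\]
Let $\cX_d$ be the set of finite unlabeled rooted trees of depth at most $d$, and $\GW_d$ the law of $T$ cut at depth $d$. The one-vertex tree is $\bullet$. For a tree $\beta$, let $|\beta|$ be its number of vertices, $D(\beta)$ the degree of its root, and $\beta_\gamma$ the number of children of the root whose subtree is $\gamma$. We put $\beta!:=\prod_\gamma\beta_\gamma!$ and $x^\beta:=\prod_\gamma x_\gamma^{\beta_\gamma}$. The depth of a vertex $v$ is $|v|$.

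\subsection{Known facts on the likelihood ratio}

For $r>0$, a real $\rho$, a function $K$ of two variables, and finite multisets $\mathbf x=\{x_1,\dots,x_c\}$ and $\mathbf x'=\{x'_1,\dots,x'_{c'}\}$, define
\begin{equation}\label{eq:Gamma}
\Gamma_{r,\rho}[K](\mathbf x,\mathbf x'):=e^{r\rho}\sum_{\mathfrak m}(\rho/r)^{|\mathfrak m|}(1-\rho)^{c+c'-2|\mathfrak m|}\prod_{(i,j)\in\mathfrak m}K(x_i,x'_j),
\end{equation}
where $\mathfrak m$ ranges over the partial matchings between $\{1,\dots,c\}$ and $\{1,\dots,c'\}$. Identify a tree with the multiset of the subtrees of the children of its root. The recursion of \cite{GML24} and \cite[Chapter 6]{Gan22} then reads
\begin{equation}\label{eq:rec}
L_0=1,\qquad L_{d+1}=\Gamma_{\lambda,s}[L_d].
\end{equation}

By \cite{GMS24} and \cite[Chapter 7]{Gan22}, there is an orthonormal family $(f_{d,\beta})_{\beta\in\cX_d}$ in $L^2(\GW_d)$ such that
\begin{equation}\label{eq:diag}
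L_d(t,t')=\sum_{\beta\in\cX_d}s^{|\beta|-1}f_{d,\beta}(t)f_{d,\beta}(t'),\qquad M_d(2)=\sum_{\beta\in\cX_d}s^{2(|\beta|-1)}<\infty .
\end{equation}
It is defined by $f_{0,\bullet}=1$ and, for $t=\{t_1,\dots,t_c\}$, by the formal identity
\begin{equation}\label{eq:gf}
\sum_{\beta\in\cX_{d+1}}f_{d+1,\beta}(t)\frac{x^\beta}{\sqrt{\beta!}}
=e^{-\sqrt\lambda x_\bullet}\prod_{i=1}^c\Big(1+\lambda^{-1/2}\sum_{\gamma\in\cX_d}x_\gamma f_{d,\gamma}(t_i)\Big).
\end{equation}
In particular $f_{d,\bullet}=1$, and each $f_{d,\beta}(t)$ is bounded by a polynomial in $|t|$, so it has moments of all orders.

Let $C_d(\beta_1,\beta_2,\beta_3):=\dE[f_{d,\beta_1}(T)f_{d,\beta_2}(T)f_{d,\beta_3}(T)]$. Multiplying three copies of \eqref{eq:gf} and taking the Poisson expectation gives, as in \cite{GMS24},
\begin{multline}\label{eq:triple}
\sum_{\beta_1,\beta_2,\beta_3}C_{d+1}(\beta_1,\beta_2,\beta_3)\frac{x^{\beta_1}y^{\beta_2}z^{\beta_3}}{\sqrt{\beta_1!\beta_2!\beta_3!}}\\
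=\exp\Big(\sum_\gamma(x_\gamma y_\gamma+x_\gamma z_\gamma+y_\gamma z_\gamma)+\lambda^{-1/2}\sum_{\gamma_1,\gamma_2,\gamma_3}C_d(\gamma_1,\gamma_2,\gamma_3)x_{\gamma_1}y_{\gamma_2}z_{\gamma_3}\Big).
\end{multline}

By Otter's theorem \cite{Ott48}, the series $\sum_\beta x^{|\beta|}$ over all finite rooted trees has radius of convergence $\alpha$, and equals $1$ at $x=\alpha$. Hence $\pi(\beta):=\alpha^{|\beta|}$ is a probability distribution. Under $\pi$ the multiplicities $\beta_\gamma$ are independent and geometric, with $\pi(\beta_\gamma\ge k)=\alpha^{k|\gamma|}$. In particular,
\begin{equation}\label{eq:meanD}
\dE_\pi[D]=\sum_\gamma\frac{\alpha^{|\gamma|}}{1-\alpha^{|\gamma|}}\ge1+\frac{\alpha^2}{1-\alpha}>1.17 .
\end{equation}

\subsection{Two elementary lemmas}

An \emph{embedding} $\varphi$ of a rooted tree $\sigma$ in a rooted tree $t$ is an injection that preserves the root and the parent relation. For $v\in\sigma$, the \emph{remainder} $t^\varphi_v$ is the subtree of $t$ rooted at $\varphi(v)$, without the branches that start at the images of the children of $v$.

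\begin{lemma}\label{lem:mecke}
Let $\sigma$ be a finite rooted tree of depth at most $d$. For $T\sim\GW_d$ and any function $G\ge0$,
\[
\dE\sum_{\varphi}G\big((T_v^\varphi)_{v\in\sigma}\big)=\lambda^{|\sigma|-1}\int G\ \mathrm d\bigotimes_{v\in\sigma}\GW_{d-|v|}.
\]
Under $\dP_d$, the same holds for the embeddings in $\tau^\star$ and the pairs of remainders in $T$ and $T'$, with $a$ and $\dP_{d-|v|}$ in place of $\lambda$ and $\GW_{d-|v|}$.
\end{lemma}

\begin{proof}
The subtrees of the children of the root form a Poisson process of intensity $\lambda\GW_{d-1}$. Under $\dP_d$, the pairs of subtrees of the common children form a Poisson process of intensity $a\dP_{d-1}$, independent of the other children. Apply the multivariate Mecke formula \cite[Chapter 4]{LP17} at the root, and use induction on $d$.
\end{proof}

\begin{lemma}[Monotonicity]\label{lem:mono}
The quantity $M_d(\theta)$ is non-decreasing in each of the coordinates $(a,w)$. If a one-sided test exists at $(a,w)$, one exists at every $(a',w')$ with $a'\ge a$ and $w'\ge w$.
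\end{lemma}

\begin{proof}
Apply one of the following operations independently to both trees. Keeping each edge with probability $p$, and retaining the component of the root, changes $(a,w)$ into $(p^2a,w)$. Giving each vertex $\Poi(\lambda'-\lambda)$ new children, each with a $\Poi(\lambda')$ Galton--Watson descent, preserves $a$ and lowers $w$ to $a/\lambda'^2$. Both operations also send the null law to the new null law. So tests can be pulled back, and the claim on $M_d$ follows from Jensen's inequality.
\end{proof}

\section{A finite-depth condition for one-sided detection}\label{sec:positive}

\subsection{From a set of candidate pairs to a test}

The next lemma shows that a set of candidate pairs yields a test once the number of true pairs in it is much larger than the square root of its null size. The statistic is a relative of the centered pair counts used in \cite{GMS24}.

\begin{lemma}\label{lem:test}
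For $n$ in an infinite set of integers, let $\cG_n$ be a set of pairs $(u,u')\in T\times T'$ of vertices at depth $n$. Assume that it is determined by the two trees cut at depth $n$, in a way that does not depend on labels. Let $N_n$ be the number of $u\in\tau^\star$ with $(u,u)\in\cG_n$. If there are $b_n>0$ such that
\[
\dE_\dQ|\cG_n|=o(b_n^2)\qquad\text{and}\qquad\liminf_n\dP(N_n\ge b_n)>0,
\]
then a one-sided test exists.
\end{lemma}

\begin{proof}
Let $\lambda+\Delta_u$ be the number of children of $u$ in $T$, and $\lambda+\Delta'_{u'}$ that of $u'$ in $T'$. Put
\[
Z_n:=\sum_{(u,u')\in\cG_n}\Delta_u\Delta'_{u'}.
\]
Choose $\delta_n\to0$ with $\dE_\dQ|\cG_n|=o(\delta_nb_n^2)$, and let $A_n:=\{|\cG_n|>\delta_nb_n^2\}\cup\{Z_n\ge ab_n/2\}$. Since $\dE_\dQ[Z_n^2]=\lambda^2\dE_\dQ|\cG_n|$, Markov's inequality gives $\dQ(A_n)\to0$.

Under $\dP$, condition on $(T,T',\tau^\star)$ up to depth $n$. The term $\Delta_u\Delta'_{u'}$ has mean $a$ if $u=u'\in\tau^\star$, and mean $0$ otherwise. Its second moment is at most $\dE[\Delta_u^4]=3\lambda^2+\lambda$. Distinct vertices of $T\cup T'$ have independent offspring. So two distinct terms are uncorrelated, unless they are indexed by $(u,v)$ and $(v,u)$ with $u,v\in\tau^\star$. Thus $Z_n$ has conditional mean $aN_n$ and conditional variance at most $2(3\lambda^2+\lambda)|\cG_n|$.

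On $\{N_n\ge b_n,\ |\cG_n|\le\delta_nb_n^2\}$, Chebyshev's inequality shows that $Z_n\ge ab_n/2$ with conditional probability $1-O(\delta_n)$. Hence $\liminf_n\dP(A_n)>0$. At depth $d$, use $A_n$ for the largest available $n<d$.
\end{proof}

\subsection{Counting paths with correlated dangling trees}

We now build $\cG_n$. The exponential tilt and the embedded branching process are standard tools for branching random walks \cite{Big77,LP92}. A related problem, the detection of a planted path in a tree, is studied in \cite{ACHZ08}.

\begin{proposition}\label{prop:positive}
If $\Psi_d(\lambda,s)>1$ for some $d$, then a one-sided test exists.
\end{proposition}

\begin{proof}
\step{Step 1: a tilted law.}
Let $Y:=\log(wL_d)$ and $\Lambda(t):=\log\dE_\dP[e^{tY}]$. This function is finite on $[-1,1]$, and $ae^{\Lambda(t)}=\psi_d(1+t)$ on $[0,1]$. Let $t_*$ minimize it on $[0,1]$. Let $\mu$ be the mean of $Y$ under the law $e^{t_*Y-\Lambda(t_*)}\dP_d$.

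If $t_*<1$, then $\mu=\Lambda'(t_*)$, which is zero if $t_*>0$ and non-negative if $t_*=0$. If $t_*=1$, the negative part of $Y$ is integrable under the tilted law, and monotone convergence gives $\mu=\Lambda'(1^-)\le0$. In all cases $Y$ is integrable under the tilted law, and
\begin{equation}\label{eq:signs}
t_*\mu\le0\le(1-t_*)\mu .
\end{equation}

\step{Step 2: a block event.}
Fix $\varepsilon>0$ with $e^{2\varepsilon}<\Psi_d$. Let $A\subset(\cX_d^2)^\ell$ be the set of sequences for which $|Y_1+\dots+Y_\ell-\mu\ell|\le\varepsilon\ell$, and put
\[
m_1:=a^{\ell+d}\,\dP_d^{\otimes\ell}(A),\qquad m_0:=\lambda^{2(\ell+d)}\,\dQ_d^{\otimes\ell}(A).
\]
By the law of large numbers under the tilted law, as $\ell\to\infty$,
\[
m_1\ge(1-o(1))\,a^d\,\Psi_d^\ell\,e^{-(t_*\mu+\varepsilon)\ell}.
\]
Moreover $\lambda^2\dQ_d=ae^{-Y}\dP_d$, so $m_0\le w^{-d}m_1e^{(\varepsilon-\mu)\ell}$. Therefore
\[
m_1^2/m_0\ge(1-o(1))\,s^{2d}\,\Psi_d^\ell\,e^{((1-t_*)\mu-2\varepsilon)\ell}.
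\]
By \eqref{eq:signs}, we can fix $\ell$ such that $m_1>1$ and $m_1^2>m_0$.

\step{Step 3: the candidate pairs.}
Let $n=j(\ell+d)$. For a vertex $u\in T$ at depth $n$, split the path from the root to $u$ into $j$ blocks of $\ell+d$ edges. At each of the first $\ell$ vertices of a block, take the remainder of the path and cut it at relative depth $d$. These $\ell$ trees do not reach below the last level of the block. Do the same for $u'\in T'$. Put $(u,u')$ in $\cG_n$ if, in every block, the resulting sequence of $\ell$ pairs of trees lies in $A$.

Lemma \ref{lem:mecke}, applied to a path in each tree, gives $\dE_\dQ|\cG_n|=m_0^j$. Under $\dP$, given everything up to depth $n$, the pairs of subtrees below the vertices of $\tau^\star$ at depth $n$ are independent with law $\dP$. Hence $(N_{j(\ell+d)})_{j\ge0}$ is a Galton--Watson process. Its mean offspring is $m_1$ by Lemma \ref{lem:mecke}. Its offspring is at most the size of a generation of $\tau^\star$, so it has finite variance.

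Consequently $N_{j(\ell+d)}/m_1^j$ converges in $L^2$ to a limit of mean $1$, and Lemma \ref{lem:test} applies with $b_n=m_1^j/2$.
\end{proof}

\subsubsection*{Proof of $(i)\iff(ii)\iff(iii)\iff(iv)$ in Theorem \ref{thm:main}}

The implication $(i)\Rightarrow(iv)$ follows from \eqref{eq:GML}. Jensen's inequality gives $M_d(\theta)\ge e^{(\theta-1)\KL_d}$, that is,
\[
\log\psi_d(\theta)\ge(2-\theta)\log(\lambda s)+(\theta-1)\big(\KL_d-2\log(1/s)\big),
\]
so $(iv)\Rightarrow(iii)$. Proposition \ref{prop:positive} is $(iii)\Rightarrow(i)$, and $(iii)\Rightarrow(ii)$ is clear. Under $(ii)$, the increasing open sets $\{\theta:\psi_d(\theta)>1\}$ cover $[1,2]$, and compactness gives $(iii)$.\qed

\subsection{Application: high correlation}

Depth one already gives a condition that is uniform in the degree. The following bound is proved in Appendix \ref{app:KL}.

\begin{lemma}\label{lem:KL1}
One has $\KL_1\ge-\frac12\log\big(1-\frac{4\lambda s^2}{4\lambda+1}\big)$.
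\end{lemma}

\begin{proposition}\label{prop:082}
If $s\ge0.82$ and $\lambda s>1$, then a one-sided test exists.
\end{proposition}

\begin{proof}
Since $\lambda>1/s$, we have $s^4+\frac{4\lambda s^2}{4\lambda+1}\ge s^4+\frac{4s^2}{4+s}$. The last expression increases with $s$ and exceeds $1.01$ at $s=0.82$. By Lemma \ref{lem:KL1}, condition $(iv)$ holds with $d=1$.
\end{proof}

\section{Stability of the impossible phase}\label{sec:stability}

\begin{proposition}\label{prop:stable}
Assume that $\psi(\theta)<1$ at $(\lambda,s)$, for some $\theta\in(1,2)$. Then $M(\theta)<\infty$ in a neighborhood of $(\lambda,s)$. In particular, no one-sided test exists in this neighborhood.
\end{proposition}

The proof adds rare \emph{red} edges to the trees and treats them as weak side information, in the spirit of robust reconstruction \cite{JM04}. To cover a whole neighborhood through Lemma \ref{lem:mono}, we must increase both $a$ and $w$. For $s\ge1/2$, even perfectly correlated red edges decrease $w$. We therefore give them the formal correlation $2$ and work with signed densities.

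\subsection{Signed kernels}

Let $\mu$ be a probability with full support on a countable set. A \emph{kernel} is a real function $K\in L^1(\mu\otimes\mu)$ whose integral in either variable is identically $1$. Let $\mathbf x,\mathbf x'$ be independent Poisson processes of intensity $r\mu$. For functions $g,g'$ with values in $[-1,0]$, and any real $\rho$,
\begin{multline}\label{eq:functional}
\dE\Big[\Gamma_{r,\rho}[K](\mathbf x,\mathbf x')\prod_{x\in\mathbf x}(1+g(x))\prod_{x'\in\mathbf x'}(1+g'(x'))\Big]\\
=\exp\big(r\mu(g)+r\mu(g')+r\rho\langle K,g\otimes g'\rangle\big),
\end{multline}
where the bracket is taken with respect to $\mu\otimes\mu$. Indeed, all sums converge absolutely, and by the Mecke formula the left side is
\[
e^{r\rho}\cdot e^{r\rho\langle K,(1+g)\otimes(1+g')\rangle}\cdot e^{r(1-\rho)\mu(1+g)-r}\cdot e^{r(1-\rho)\mu(1+g')-r}.
\]
A finite signed measure on finite multisets, or on pairs of them, is determined by its generating function. Taking $g=0$ or $g'=0$ therefore shows that $\Gamma_{r,\rho}[K]$ is again a kernel.

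\begin{lemma}\label{lem:weak}
Fix $\theta\in(1,2)$ and $R\ge1$. As $\varepsilon\to0$, we have $\|\Gamma_{\varepsilon,2}[K]-1\|_\theta\to0$, uniformly over $\mu$ and over the kernels with $\|K\|_\theta\le R$.
\end{lemma}

\begin{proof}
Take $\varepsilon\le1$ and condition on the sizes $c,c'$ of the two processes. By Minkowski's inequality, the conditional $L^\theta$ norm of $\Gamma_{\varepsilon,2}[K]$ is at most
\[
e^{2\varepsilon}\sum_k\binom ck\binom{c'}kk!\,(2R/\varepsilon)^k\le e^{2\varepsilon}\sqrt{c!\,c'!}\,(8R/\varepsilon)^{(c+c')/2}.
\]
These sizes have probability at most $\varepsilon^{c+c'}/(c!\,c'!)$. So the event $c+c'\ge1$ contributes at most $e^{4\varepsilon}\sum_{c+c'\ge1}(8R\varepsilon^{1-\theta/2})^{c+c'}=o(1)$ to $\dE|\Gamma_{\varepsilon,2}[K]|^\theta$. This event has probability at most $2\varepsilon$, and outside it $\Gamma_{\varepsilon,2}[K]=e^{2\varepsilon}$.
\end{proof}

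We also need an iterated form of the von Bahr--Esseen inequality \cite{vBE65}.

\begin{lemma}\label{lem:vBE}
Let $(\xi_i)_{i\in I}$ be finitely many independent variables, and let $\theta\in(1,2]$. For each $J\subset I$, let $H_J\in L^\theta$ be a function of $(\xi_i)_{i\in J}$ that has mean zero in each of these variables separately. Then
\[
\dE\Big|\sum_JH_J\Big|^\theta\le\sum_J2^{|J|}\,\dE|H_J|^\theta.
\]
\end{lemma}

\begin{proof}
For real $x,y$, we have $|x+y|^\theta\le|x|^\theta+\theta\,\mathrm{sgn}(x)|x|^{\theta-1}y+2|y|^\theta$. Fix $i\in I$, and apply this with $x=\sum_{J\not\ni i}H_J$ and $y=\sum_{J\ni i}H_J$. The middle term has mean zero. Conclude by induction on $|I|$, conditioning on $\xi_i$ to treat $y$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stable}}

Write $\psi=\psi(\theta)<1$ and $M=M(\theta)<\infty$ for the values at $(\lambda,s)$.

\step{Step 1: colored trees.}
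Consider two independent Galton--Watson trees in which each vertex has $\Poi(\lambda)$ children through black edges and $\Poi(\varepsilon)$ children through red edges. Define kernels on pairs of colored trees of depth at most $d$ by $\widetilde L_0=1$ and
\begin{equation}\label{eq:colored}
\widetilde L_{d+1}=\Gamma_{\lambda,s}[\widetilde L_d](\text{black children})\cdot\Gamma_{\varepsilon,2}[\widetilde L_d](\text{red children}).
\end{equation}
Let $\lambda'=\lambda+\varepsilon$ and $\lambda's'=\lambda s+2\varepsilon$. For small $\varepsilon$, we have $s'<1$, $a'>a$ and $w'=(a+2\varepsilon)/(\lambda+\varepsilon)^2>w$. The last inequality uses $s<1$.

Apply \eqref{eq:functional} to both factors of \eqref{eq:colored}, with functions $g,g'$ that ignore colors. The two exponents add up to the exponent for $(\lambda',s')$. By induction, the conditional expectation of $\widetilde L_d$ given the uncolored trees is the likelihood ratio $L_d$ for the parameters $(\lambda',s')$. By Jensen's inequality and Lemma \ref{lem:mono}, it suffices to prove that, for some small $\varepsilon$,
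\begin{equation}\label{eq:goal}
\dE|\widetilde L_d|^\theta\le4M\qquad\text{for all }d.
\end{equation}
The absence of a one-sided test then follows from H\"older's inequality, which gives $\dP_d(A)\le M(\theta)^{1/\theta}\dQ_d(A)^{1-1/\theta}$ at each point of the neighborhood.

\step{Step 2: choice of $\varepsilon$.}
A \emph{shape} $\sigma$ is a finite unlabeled rooted tree with a set of marked vertices that contains every leaf other than the root. Let $k(\sigma)$ be its number of marks and $\aut(\sigma)$ its number of mark-preserving automorphisms. We claim that for some $y\in(0,1]$,
\begin{equation}\label{eq:shapes}
\sum_\sigma\psi^{|\sigma|-1}y^{k(\sigma)}\le4.
\end{equation}
Consider plane marked trees of depth less than $h$ in which every childless vertex is marked. Let $g_h$ be their total weight, with weight $\psi$ per vertex and $y$ per mark. Then
\[
g_0=0,\qquad g_{h+1}=\psi\Big(y+(1+y)\frac{g_h}{1-g_h}\Big).
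\]
The number $g=(1-\psi)/2$ satisfies $\psi g/(1-g)<g$. So for small $y$, all $g_h$ are at most $g$. Decomposing at the root bounds the sum in \eqref{eq:shapes} by $(1+y)/(1-g)\le4$.

By Lemma \ref{lem:weak}, we can now fix $\varepsilon$ such that $\|\Gamma_{\varepsilon,2}[K]-1\|_\theta^\theta\le y/4$ whenever $\|K\|_\theta^\theta\le4M$. We prove \eqref{eq:goal} by induction. It holds for $d=0$; assume it at all depths less than $d$.

\step{Step 3: expansion in the red edges.}
Let $t,t'$ be the black components of the two roots. They are independent with law $\GW_d$. For $v\in t$ with $|v|<d$, let $\xi_v$ be the multiset of colored subtrees attached to $v$ by red edges. Define $\xi'_{v'}$ in the same way. Given $(t,t')$, all these variables are independent. For $|v|=|v'|<d$, put
\[
h_{v,v'}:=\Gamma_{\varepsilon,2}[\widetilde L_{d-|v|-1}](\xi_v,\xi'_{v'})-1.
\]
This variable has mean zero in each of its two arguments, and $\dE|h_{v,v'}|^\theta\le y/4$.

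A \emph{partial isomorphism} $\mathfrak m$ is a rooted isomorphism between subtrees of $t$ and $t'$ that contain the roots. We view it as a set of pairs of vertices. Unrolling \eqref{eq:colored} gives
\[
\widetilde L_d=\sum_{\mathfrak m}\omega(\mathfrak m)\prod_{\substack{(v,v')\in\mathfrak m\\|v|<d}}(1+h_{v,v'}),\qquad
\omega(\mathfrak m):=w^{|\mathfrak m|-1}\prod_{\substack{(v,v')\in\mathfrak m\\|v|<d}}e^a(1-s)^{\partial v+\partial v'},
\]
where $\partial v$ is the number of black children of $v$ left unmatched by $\mathfrak m$. To extend a partial isomorphism $\mathfrak n$, one chooses a partial isomorphism in each pair of remainders $(t_v^{\mathfrak n},t'^{\,\mathfrak n}_{v'})$. So \eqref{eq:rec} gives
\begin{equation}\label{eq:factor}
\Omega(\mathfrak n):=\sum_{\mathfrak m\supset\mathfrak n}\omega(\mathfrak m)=w^{|\mathfrak n|-1}\prod_{(v,v')\in\mathfrak n}L_{d-|v|}\big(t_v^{\mathfrak n},t'^{\,\mathfrak n}_{v'}\big).
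\end{equation}
Expanding the products of the $1+h_{v,v'}$, we obtain
\[
\widetilde L_d=\sum_{(\mathfrak n,S)}\Omega(\mathfrak n)\prod_{(v,v')\in S}h_{v,v'}.
\]
Here $S\subset\mathfrak n$ is a set of pairs of depth less than $d$, and $\mathfrak n$ is the smallest partial isomorphism containing $S$. Marking the elements of $S$ gives each $(\mathfrak n,S)$ a shape.

\step{Step 4: the moment bound.}
Group the terms according to the two projections $J\subset t$ and $J'\subset t'$ of $S$. Call $H_{J,J'}$ the sum of a group. Given $(t,t')$, it has mean zero in each of the $2|J|$ variables on which it depends. A non-empty group has a single shape $\sigma$ and $\aut(\sigma)$ terms. Within a term, the factors $h_{v,v'}$ are independent. Lemma \ref{lem:vBE} and the convexity of $|x|^\theta$ give
\[
\dE\big[|\widetilde L_d|^\theta\,\big|\,t,t'\big]\le\sum_\sigma y^{k(\sigma)}\aut(\sigma)^{\theta-1}\sum_{(\mathfrak n,S)\text{ of shape }\sigma}\Omega(\mathfrak n)^\theta .
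\]
Each $(\mathfrak n,S)$ of shape $\sigma$ comes from exactly $\aut(\sigma)$ pairs of embeddings of $\sigma$ in $t$ and $t'$. By \eqref{eq:factor} and Lemma \ref{lem:mecke}, the inner sum has expectation at most
\[
\aut(\sigma)^{-1}(\lambda^2w^\theta)^{|\sigma|-1}M^{|\sigma|}=\aut(\sigma)^{-1}M\psi^{|\sigma|-1}.
\]
Since $\aut(\sigma)^{\theta-2}\le1$, inequality \eqref{eq:shapes} yields \eqref{eq:goal}.\qed

\subsection{End of the proof of Theorem \ref{thm:main}}

Fix $\lambda>1$ and consider the set of $s\in(0,1)$ for which a one-sided test exists. It is non-empty by Proposition \ref{prop:082}, and closed upwards by Lemma \ref{lem:mono}. The moment $M_d$ is a sum of non-negative continuous functions of $(s,\theta)$, so $\Psi_d$ is lower semicontinuous in $s$. By $(iii)$, the set is therefore open. It is thus an interval $(s_c,1)$ with $s_c\ge1/\lambda$. On this interval $\Psi>1$, while $\Psi(\lambda,s_c)\le1$.

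Suppose that $\Psi(\lambda,s_c)<1$. As $\psi(1)=\lambda s_c\ge1$, we have $\psi(\theta)<1$ for some $\theta\in(1,2]$. We may take $\theta<2$, because $M(\theta)\le M(2)^{\theta/2}$. Proposition \ref{prop:stable} then rules out one-sided tests slightly above $s_c$, a contradiction. Hence $\Psi(\lambda,s_c)=1$.

Finally, for $s<s_c$, Lemma \ref{lem:mono} and \eqref{eq:psi} give $\Psi(\lambda,s)\le(s/s_c)\Psi(\lambda,s_c)<1$.\qed

\section{The intermediate regime}\label{sec:intermediate}

In this section and the next, likelihood ratios are taken at $s=\sqrt\alpha$. By \eqref{eq:diag}, $M(2)=1/\alpha$, so $\psi(2)=1$ and $L_d$ converges in $L^2(\dQ)$ to $L_\infty=\mathrm d\dP/\mathrm d\dQ$. Define the probability
\[
\nu:=\alpha L_\infty^2\,\dQ=\alpha L_\infty\,\dP .
\]

\begin{proposition}\label{prop:entropy}
For $\lambda>1$, one has $s_c(\lambda)=\sqrt\alpha$ if and only if $\KL(\nu\|\dP)\le\log(\lambda\sqrt\alpha)$.
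\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, $s_c(\lambda)=\sqrt\alpha$ if and only if $\psi(2-t)\ge1$ for all $t\in[0,1]$. The function $\psi(2-t)=\dE_\nu[(wL_\infty)^{-t}]$ is finite and convex on $[0,1]$, and equals $1$ at $t=0$. So the condition holds if and only if its right derivative at $0$ is non-negative. By monotone convergence, this derivative is
\[
-\dE_\nu[\log(wL_\infty)]=\log(\lambda\sqrt\alpha)-\KL(\nu\|\dP)\in[-\infty,\infty).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:strict}
If $1<\lambda\le2.3$, then $s_c(\lambda)>\sqrt\alpha$.
\end{proposition}

\begin{proof}
We bound $\KL(\nu\|\dP)$ from below using only the root degrees $c,c'$ of the two trees. Let $\mathsf e$ be the tree with one edge, and let $d\ge1$. By \eqref{eq:gf}, $c=\lambda+\sqrt\lambda f_{d,\mathsf e}(T)$. The coefficient of $z^{\mathsf e}=z_\bullet$ in \eqref{eq:triple} is $(x_\bullet+y_\bullet+\lambda^{-1/2}x\cdot y)e^{x\cdot y}$. Hence $C_d(\beta,\beta,\mathsf e)=D(\beta)/\sqrt\lambda$, and so $\dE[c\,f_{d,\beta}(T)^2]=\lambda+D(\beta)$.

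By the conditional Jensen inequality and \eqref{eq:diag},
\[
\dE_\nu[c]\ge\alpha\,\dE_\dQ[cL_d^2]=\sum_{\beta\in\cX_d}\pi(\beta)\big(\lambda+D(\beta)\big).
\]
Letting $d\to\infty$ and using \eqref{eq:meanD}, we get $\dE_\nu[c]\ge\lambda+1.17$, and likewise for $c'$. Now apply $\KL(\nu\|\dP)\ge\dE_\nu[g]-\log\dE_\dP[e^g]$ with $g=(c+c')/4$:
\[
\KL(\nu\|\dP)\ge\frac{\lambda+1.17}2-\lambda\big[s(e^{1/2}-1)+2(1-s)(e^{1/4}-1)\big]\ge0.585-0.116\,\lambda .
\]
For $\lambda\le2.3$ the right side exceeds $0.31$, whereas $\log(\lambda\sqrt\alpha)<0.30$. Conclude by Proposition~\ref{prop:entropy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phases}, except point $(c)$]
The lower bound on $s_c$ comes from $\theta=1$ and $\theta=2$, and the upper bound from Proposition \ref{prop:082}. Let $1<\lambda<\lambda'$. By Lemma \ref{lem:mono}, there is no one-sided test at $(\lambda',\lambda s_c(\lambda)/\lambda')$, nor at $(\lambda,\lambda s_c(\lambda')/\lambda')$. Hence
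\[
\frac\lambda{\lambda'}\le\frac{s_c(\lambda')}{s_c(\lambda)}\le\frac{\lambda'}\lambda .
\]
So $s_c$ is continuous and $\lambda s_c(\lambda)$ is non-decreasing. The set where $\lambda s_c(\lambda)=1$ contains $1/0.82$, and by Proposition \ref{prop:strict} it does not contain $1/\sqrt\alpha$. It is therefore an interval $(1,\lambda_{\rm t}]$ with $1/0.82\le\lambda_{\rm t}<1/\sqrt\alpha$. This proves $(a)$, and $(b)$ follows from $(a)$ and Proposition \ref{prop:strict}.
\end{proof}

\section{Otter's threshold is exact at finite degree}\label{sec:otter}

We keep $s=\sqrt\alpha$, and must show that $\psi\ge1$ on $[1,2]$ when $\lambda\ge10^6$. A bound on the third moment of $L_d$ would give this by convexity. However, that moment is already infinite for $d=1$, because of vertices with very many children. We therefore damp the expansion \eqref{eq:diag}, bound a damped third moment, and interpolate.

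\subsection{A parking process on Otter's trees}

Let $B:=\log72$. Define recursively
\begin{equation}\label{eq:parking}
X(\beta):=\log\big(D(\beta)!\big)+\sum_\gamma\beta_\gamma\,U(\gamma),\qquad U(\gamma):=(X(\gamma)-B)_+ .
\end{equation}
In words, a vertex with $D$ children produces a load $\log(D!)$, each vertex absorbs up to $B$, and the excess is passed to the parent. This is a parking process. On critical Galton--Watson trees, such processes have a phase where the mean flux is finite \cite{GP19,CH22}. We need the analogue under $\pi$, which is proved in Appendix \ref{app:parking}.

\begin{lemma}\label{lem:parking}
One has $\dE_\pi[X]\le B$.
\end{lemma}

One numerical bound is used twice. We have $0.338<\pi(\bullet)<0.339$, and every other tree has $\pi(\gamma)\le\alpha^2<0.115$. So if $h$ is convex and non-decreasing on $[0,0.339]$, with $h(0)=0$, then
\begin{equation}\label{eq:numeric}
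\sum_\gamma h\big(\alpha^{|\gamma|}\big)\le h(0.339)+\frac{0.662}{0.115}\,h(0.115)\le h(0.339)+5.76\,h(0.115).
\end{equation}

\subsection{A damped third moment}

Define
\[
S_d:=\sum_{\beta_1,\beta_2,\beta_3\in\cX_d}s^{|\beta_1|+|\beta_2|+|\beta_3|-3}\,e^{-(X(\beta_1)+X(\beta_2))/2}\,C_d(\beta_1,\beta_2,\beta_3)^2 .
\]

\begin{lemma}\label{lem:third}
If $\lambda\ge10^6$, then $S_d\le1070$ for all $d$.
\end{lemma}

\begin{proof}
We have $S_0=1$. Assume that $S_d\le1070$.

\step{Step 1: the Fock norm.}
For a formal series $F=\sum_{\mathbf i}F_{\mathbf i}\,(x,y,z)^{\mathbf i}$ in the variables $x_\gamma,y_\gamma,z_\gamma$, let $\|F\|^2:=\sum_{\mathbf i}|F_{\mathbf i}|^2\,\mathbf i!$. In finitely many variables, this is $\dE|F|^2$ evaluated at independent standard complex Gaussians. It is therefore invariant under orthogonal changes of variables. It is also multiplicative over disjoint sets of variables.

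If $F$ and $G$ are homogeneous of degrees $(m_1,m_2,m_3)$ and $(n_1,n_2,n_3)$ in $(x,y,z)$, then
\begin{equation}\label{eq:product}
\|FG\|^2\le\|F\|^2\,\|G\|^2\prod_{i=1}^3\binom{m_i+n_i}{m_i}.
\end{equation}
Indeed, the Cauchy--Schwarz inequality gives
\[
|(FG)_{\mathbf k}|^2\,\mathbf k!\le\Big(\sum_{\mathbf i+\mathbf j=\mathbf k}\frac{\mathbf k!}{\mathbf i!\,\mathbf j!}\Big)\sum_{\mathbf i+\mathbf j=\mathbf k}|F_{\mathbf i}|^2\,\mathbf i!\,|G_{\mathbf j}|^2\,\mathbf j!,
\]
where $\mathbf i$ has degrees $(m_1,m_2,m_3)$. By Vandermonde's identity, the first factor is the product of binomials.

\step{Step 2: $S_{d+1}$ as a norm.}
In \eqref{eq:triple}, multiply $x_\gamma$ and $y_\gamma$ by $s^{|\gamma|/2}e^{-U(\gamma)/4}$, and $z_\gamma$ by $s^{|\gamma|/2}$. The right side becomes $e^{q_2+q_3}$, with $q_2$ quadratic and $q_3$ cubic. Let $\cD$ be the operator that multiplies the component of degrees $(m_1,m_2,m_3)$ by $(m_1!\,m_2!)^{-1/4}$. By \eqref{eq:parking},
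\begin{equation}\label{eq:Snorm}
\sqrt{S_{d+1}}=\|\cD e^{q_2+q_3}\|\le\sum_{k\ge0}\big\|\cD(e^{q_2}q_3^k/k!)\big\|.
\end{equation}
Since $U\ge X-B$ and $s^3<0.2$, the number $\kappa:=\|q_3\|$ satisfies
\begin{equation}\label{eq:kappa}
\kappa^2\le\frac{s^3e^BS_d}\lambda\le\frac{0.2\cdot72\cdot1070}{10^6}<\frac1{64}.
\end{equation}

\step{Step 3: the cubic part.}
Repeated use of \eqref{eq:product} gives $\|q_3^k/k!\|^2\le k!\,\kappa^{2k}$. The damping is designed to cancel this factor $k!$. Let $E_m$ be the component of $e^{q_2}$ of degrees $m=(m_1,m_2,m_3)$. Different degrees are orthogonal, so \eqref{eq:product} gives
\[
\big\|\cD(e^{q_2}q_3^k/k!)\big\|^2\le\kappa^{2k}\sum_m\|E_m\|^2\binom{m_3+k}k\prod_{i=1}^2\left[\frac1{m_i!}\binom{m_i+k}k\right]^{1/2}.
\]
For all $n\ge0$, we have $\binom{n+k}k\le(4/3)^n4^k$ and $(16/3)^n/n!\le36$. Therefore
\begin{equation}\label{eq:cubic}
\big\|\cD(e^{q_2}q_3^k/k!)\big\|^2\le36\,(4\kappa)^{2k}\,\Sigma,\qquad\Sigma:=\sum_m\|E_m\|^2\,2^{-m_1-m_2}(4/3)^{m_3}.
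\end{equation}

\step{Step 4: the quadratic part.}
The coefficients of $q_2$ are non-negative, so replacing $U$ by $0$ can only increase $\Sigma$. Thus, with three scalar variables $x,y,z$,
\[
\Sigma\le\prod_\gamma\Big\|\exp\Big(s^{|\gamma|}\big(\tfrac12xy+\sqrt{2/3}\,(x+y)z\big)\Big)\Big\|^2 .
\]
An orthogonal change of variables turns $\frac12xy+\sqrt{2/3}\,(x+y)z$ into $\frac12\sum_ig_iv_i^2$. Here $g_1=-1/2$, and $g_2,g_3$ are the roots of $g^2-g/2-4/3$. In particular all $g_i^2<2.05$. For $|r|<1$, we have
\[
\|e^{rv^2/2}\|^2=\sum_n\binom{2n}n(r/2)^{2n}=(1-r^2)^{-1/2}.
\]
So $\log\Sigma\le\sum_\gamma h(\alpha^{|\gamma|})$, where
\[
h(p):=-\frac12\sum_i\log(1-pg_i^2)=-\frac12\log\Big[\Big(1-\frac p4\Big)\Big(1-\frac{35p}{12}+\frac{16p^2}9\Big)\Big].
\]
As $h(0.339)<0.82$ and $h(0.115)<0.202$, inequality \eqref{eq:numeric} gives $\Sigma\le e^2$.

By \eqref{eq:Snorm}, \eqref{eq:kappa} and \eqref{eq:cubic}, we conclude that $\sqrt{S_{d+1}}\le6e\sum_k2^{-k}=12e$. Finally $144e^2<1070$.
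\end{proof}

\subsection{Interpolation, proof of Theorem \ref{thm:phases}$(c)$}

We use Stein's method of analytic families \cite{Ste56}. Let $\lambda\ge10^6$, and fix $d$ and a finite set $\cB\subset\cX_d$. For complex $\zeta$ with $0\le\operatorname{Re}\zeta\le1$, put
\[
F_\zeta:=\sum_{\beta\in\cB}s^{|\beta|-1}e^{-\zeta X(\beta)/2}f_{d,\beta}(T)f_{d,\beta}(T'),\qquad G(\zeta):=L_d^{\zeta/2}F_\zeta .
\]
We have $|L_d^{\zeta/2}|^2\le1+L_d$, and the $f_{d,\beta}$ have all moments. So $G$ is a bounded continuous function from the strip to $L^2(\dQ)$, analytic in the interior.

On the line $\operatorname{Re}\zeta=0$, orthonormality gives $\|G(\zeta)\|_2^2\le1/\alpha$. On the line $\operatorname{Re}\zeta=1$, expand $L_d$ by \eqref{eq:diag} and integrate over $T$ and $T'$ separately. This gives
\begin{align*}
\|G(\zeta)\|_2^2&=\dE_\dQ\big[L_d|F_\zeta|^2\big]\\
&=\sum_{\substack{\beta_1,\beta_2\in\cB\\\beta_3\in\cX_d}}s^{|\beta_1|+|\beta_2|+|\beta_3|-3}\,e^{-(\zeta X(\beta_1)+\bar\zeta X(\beta_2))/2}\,C_d(\beta_1,\beta_2,\beta_3)^2\le S_d .
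\end{align*}
By the three-lines theorem and Lemma \ref{lem:third}, $\|G(t)\|_2^2\le\alpha^{t-1}1070^t$ for $t\in[0,1]$. The Cauchy--Schwarz inequality now gives
\[
\Big(\frac1\alpha\sum_{\beta\in\cB}\pi(\beta)e^{-tX(\beta)/2}\Big)^2=\dE_\dQ\big[L_d^{1-t/2}G(t)\big]^2\le M(2-t)\,\alpha^{t-1}1070^t .
\]
Let $d$ and $\cB$ increase so as to exhaust all trees. By Jensen's inequality and Lemma \ref{lem:parking}, the limit of the left side is at least $\alpha^{-2}e^{-tB}$. Therefore, by the numerical bound in \eqref{eq:kappa},
\[
\psi(2-t)=(\lambda/s)^t\,\alpha M(2-t)\ge\Big(\frac\lambda{1070\,s^3e^B}\Big)^t\ge1 .
\]
Since $\psi(2)=1$, we get $\Psi(\lambda,\sqrt\alpha)=1$, and Theorem \ref{thm:main} gives $s_c(\lambda)=\sqrt\alpha$.\qed

\medskip
Corollary \ref{cor:graphs} follows from Theorems \ref{thm:main} and \ref{thm:phases}, Proposition \ref{prop:082}, and the guarantee for \texttt{MPAlign} recalled after \eqref{eq:GML}.

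\section*{Conclusion and research directions}

The equation $\Psi(\lambda,s)=1$ describes the whole boundary of one-sided detection, but it is implicit, and we have no closed form for its solution in the intermediate regime. We have also not proved that $s_c$ is non-increasing. If it is, then the degrees with $s_c(\lambda)=\sqrt\alpha$ form a half-line, whose endpoint lies between $2.3$ and $10^6$ and is determined by Proposition \ref{prop:entropy}.

It is conjectured in \cite{Gan22,GML24} that partial alignment is computationally hard whenever tree detection fails. This remains open. By Theorem \ref{thm:phases}$(b)$, the conjecture now predicts hard instances strictly above Otter's threshold, for example at $\lambda=2$. There, detecting the correlation of the two graphs would be easy while aligning them would not.

\appendix
\section{Additional proofs}\label{app}

\subsection{Proof of Lemma \ref{lem:KL1}}\label{app:KL}

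Let $p(c,c')$ be the law of the two root degrees under $\dP$, and write $I(s)=\KL_1$. The pair $(c,c')$ is built from a shared $\Poi(\lambda s)$ variable and two private $\Poi(\lambda(1-s))$ variables. So for $g$ of polynomial growth,
\[
\partial_s\dE_\dP[g]=\lambda\,\dE_\dP\big[g(c+1,c'+1)-g(c+1,c')-g(c,c'+1)+g(c,c')\big].
\]
Locally uniformly in $s\in(0,1)$, both $\log L_1$ and $\partial_s\log L_1$ have polynomial growth. Also $\dE_\dP[\partial_s\log L_1]=0$. Hence $I'(s)$ is given by the formula above with $g=\log L_1$.

Let $p^+(c,c'):=(c+1)p(c+1,c')/\lambda$. By the Mecke formula, $p^+$ is the law of $(c,c'+b)$, where $b$ is an independent Bernoulli variable of parameter $s$. Moreover $L_1(c+1,c')/L_1(c,c')=p^+/p$. Consequently
\[
\frac s\lambda I'(s)=\sum(p^+-p)\log\frac{p^+}p\ge2\sum\frac{(p^+-p)^2}{p^++p},
\]
where we used that the logarithmic mean is at most the arithmetic mean.

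The function $\phi=c'-sc-\lambda(1-s)-s/2$ has mean $-s/2$ and variance $\lambda(1-s^2)$ under $p$. Under $p^+$, it has mean $s/2$ and variance $\lambda(1-s^2)+s(1-s)$. By the Cauchy--Schwarz inequality,
\[
2\sum\frac{(p^+-p)^2}{p^++p}\ge\frac{2\big(\sum(p^+-p)\phi\big)^2}{\sum(p^++p)\phi^2}=\frac{s^2}{\lambda(1-s^2)+(2s-s^2)/4}\ge\frac{s^2}{\lambda(1-s^2)+1/4}.
\]
So $I'(s)\ge s/(1+\frac1{4\lambda}-s^2)$. Integrating from $0$ and using $I\ge0$ gives the claim.\qed

\subsection{Proof of Lemma \ref{lem:parking}}\label{app:parking}

The argument is a variance identity like the one in Kingman's bound for queues \cite{Kin62}, followed by a continuity argument.

For $0<x<\alpha$, let $m:=\sum_\beta x^{|\beta|}<1$, and work under the law $\pi_x(\beta):=x^{|\beta|}/m$. By induction $X(\beta)\le\log((|\beta|-1)!)$. So $X$ has all moments under $\pi_x$. The mean $u=u(x):=\dE[U]$ is continuous in $x$, and tends to $0$ as $x\to0$.

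The multiplicities $\beta_\gamma$ are independent and geometric. We can therefore write $\beta_\gamma=\sum_{j\ge1}jN_{j,\gamma}$, with independent $N_{j,\gamma}\sim\Poi(x^{j|\gamma|}/j)$. The terms $j=1$ amount to $N\sim\Poi(m)$ independent trees of law $\pi_x$. Hence
\begin{equation}\label{eq:rde}
X=W+\sum_{i=1}^NU_i,\qquad W:=\log(D!)+V,\qquad V:=\sum_{j\ge2}\sum_\gamma jN_{j,\gamma}U(\gamma),
\end{equation}
where the $U_i$ are independent copies of $U$, independent of $(N,W)$.

\step{Step 1: $\|W\|_2\le\omega:=1.7$.}
For all integers $D\ge0$, we have $\log^2(D!)\le2^D-D-1$. This is checked directly up to $D=7$. Beyond that, at each step the left side less than doubles and the right side more than doubles. The right side is non-decreasing in $D$, and $D$ is stochastically largest at $x=\alpha$. By \eqref{eq:numeric} with $h(p)=\log\frac{1-p}{1-2p}$,
\[
\dE_\pi[2^D]\le\exp(0.72+5.76\cdot0.14)<4.62.
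\]
With \eqref{eq:meanD}, this gives $\|\log(D!)\|_2^2\le2.45<1.6^2$.

Next, if $|\gamma|=n$, then $U(\gamma)\le u_n:=\big(\log\frac{(n-1)!}{72}\big)_+$, which vanishes for $n\le5$. Both $\alpha^nu_n$ and $\alpha^nu_n^2$ are less than $0.004$. This is checked for $n=6,7,8$, and $u_{n+1}\le1.5\,u_n$ for $n\ge8$. Since $\sum_\gamma\alpha^{|\gamma|}=1$,
\[
\dE[V]\le\max_{n\ge6}\frac{\alpha^nu_n}{1-\alpha^n}<0.005,\qquad\Var V\le\max_{n\ge6}\frac{2\alpha^nu_n^2}{(1-\alpha^n)^2}<0.009 .
\]
So $\|V\|_2\le0.1$, and $\|W\|_2\le\omega$.

\step{Step 2: a forbidden value of $u$.}
Let $\varsigma$ be the standard deviation of $W$. By \eqref{eq:rde}, $\dE[X]=\dE[W]+mu$ and
\[
\Var X=m\Var U+\Var(W+uN)\le\Var U+(\varsigma+u)^2 .
\]
On the other hand, $X-B=U-R$, where $R:=(B-X)_+$. We have $UR=0$ and $\dE[R]=u+B-\dE[X]\ge B-\dE[W]$. So
\[
\Var X=\Var U+\Var R+2u\,\dE[R]\ge\Var U+2u(B-\dE[W]).
\]
Comparing the two bounds, and using $\varsigma+\dE[W]\le\sqrt2\,\omega$, we get
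\[
2uB\le\omega^2+u^2+2\sqrt2\,\omega u .
\]
This fails at $u=\omega$, because $B>4.27>(1+\sqrt2)\omega$. By continuity, $u(x)<\omega$ for all $x<\alpha$. Hence
\[
\sum_\beta x^{|\beta|}X(\beta)\le\dE[X]\le2\omega<B.
\]
Letting $x\uparrow\alpha$ concludes the proof, by monotone convergence.\qed

\end{document}
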